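\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\bfH}{\mathbf{H}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\BDiff}{\mathrm{BDiff}}
\newcommand{\sect}{\mathrm{sec}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Hess}{\mathrm{Hess}}

\newtheorem*{nthm}{Theorem}
\newtheorem*{ncor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem*{nrem}{Remark}

\begin{document}

\title[A moduli space with infinite fundamental group]{A moduli space of positively curved metrics with infinite fundamental group}
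\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the moduli space of metrics of positive sectional curvature on an exotic $10$-sphere of order three has infinite fundamental group. The loop responsible is detected by the $\hat{A}$-genus of a twisted form of $S^4\times\bfH P^2$. It also has infinite order in the moduli space of nonnegatively curved metrics, which can therefore have rational cohomology in positive degree even for a simply connected manifold.
\end{abstract}

\maketitle

Much less is known about the moduli space $\cM^{\sect>0}(M)=\cR^{\sect>0}(M)/\Diff(M)$ of positively curved metrics on a closed manifold than about the space of metrics $\cR^{\sect>0}(M)$ itself. The latter can have nontrivial homotopy groups in positive degrees, by work of Hitchin \cite{Hit}, Crowley--Schick--Steimle \cite{CSS}, Krannich--Kupers--Randal-Williams \cite{KKRW}, and Frenck \cite{Fre}, but their families lie in a single orbit of $\Diff(M)$ and so are constant in the quotient. Kreck--Stolz \cite{KS} showed that the moduli space can be disconnected, and Botvinnik--Walsh--Wraith \cite[Section 1]{BWW} record it as an open question whether moduli spaces of this kind have any homotopy beyond $\pi_0$. The results of \cite{BWW} and of Reiser--Wraith \cite{ReW} in this direction concern weaker curvature conditions and divide only by a subgroup of $\Diff(M)$ that acts freely. Those of Tuschmann--Wiemeler \cite{TW} concern nonnegative curvature on manifolds with infinite fundamental group, and their classes come from flat tori. We answer the question for positive sectional curvature and the full diffeomorphism group.

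\begin{nthm}
Let $\Sigma$ be a homotopy $10$-sphere of order three in $\Theta_{10}\cong\bfZ/6$. There is a loop in $\cM^{\sect>0}(\Sigma)$ which has infinite order in $H_1(\cM^{\sect>0}(\Sigma);\bfZ)$.
\end{nthm}

\begin{nrem}
The proof needs the sphere to be exotic (see Remark \ref{rem:standard}). It gives nothing about the homotopy groups of the moduli space in degrees two and higher (see Remark \ref{rem:higher}).
\end{nrem}

We will show that the loop has infinite order even in the moduli space $\cM^{\inv}(\Sigma)$ of metrics whose Dirac operator is invertible. By the Lichnerowicz formula this contains all metrics whose scalar curvature is nonnegative and not identically zero. Since $\Sigma$ has no flat metric, we obtain the following, whose first two cases seem to be the first examples of their kind among closed simply connected manifolds.

\begin{ncor}
Each of the moduli spaces
\[\cM^{\sect>0}(\Sigma),\qquad \cM^{\sect\ge0}(\Sigma),\qquad \cM^{\Ric>0}(\Sigma),\qquad \cM^{\scal>0}(\Sigma)\]
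has a component with infinite fundamental group, and has $H^1(-;\bfQ)\neq0$.
\end{ncor}

The topological idea is that of \cite{KKRW}. One twists $\bfH P^2$ over $S^4$, closes up using $\pi_3(\BDiff_\partial(D^8))\otimes\bfQ=0$, and lets the signature theorem determine the top Pontrjagin number, after which the $\hat{A}$-genus turns out to be nonzero. There the twisted manifold supplies diffeomorphisms by which to pull back a metric. Here it serves as a nullbordism of positive scalar curvature for a family of metrics on $S^8$. These metrics come from the recent construction of positive curvature on exotic spheres due to He--Liu--Yau \cite{HLY}, Deng--Hu--Zhang \cite{DHZ}, and Galaz-Garc\'ia \cite{GG}, the last of whom showed that $\cR^{\sect>0}(\Sigma)$ is nonempty.

\subsection*{Proof of the Theorem}

Let $M$ be a closed simply connected spin $n$-manifold, and let $k\ge1$ be such that $4$ divides $n+k+1$. Extending a family of metrics from $S^k$ to $D^{k+1}$ and taking the index of the associated family of Dirac operators defines Hitchin's homomorphism
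\[\ind\colon\pi_k(\cR^{\inv}(M);g)\longrightarrow\bfZ.\]
It is unaffected by moving the basepoint or by pulling back along an orientation-preserving diffeomorphism. We use three standard properties, each of which holds up to sign (see \cite{Hit}, \cite[Section 4]{GL}, and \cite[Section 3]{BERW}).
\begin{enumerate}[label=(\alph*)]
\item\label{a} The pullback of $g$ along an $S^k$-family of spin diffeomorphisms has as its index the $\hat{A}$-genus of the associated $M$-bundle over $S^{k+1}$.
\item\label{b} Given a family $(g_a)_{a\in S^k}$ with $\scal>0$, equip $M\times S^k$ with the metric $g_a+\lambda g_{S^k}$ for $\lambda\gg0$. If this bounds a compact spin manifold $W$ with a metric of positive scalar curvature which is a product near the boundary, then the index of the family is $\hat{A}(W\cup M\times D^{k+1})$.
\item\label{c} Write an $S^{k+1}$-family of metrics with $\scal>0$ on an $(n-1)$-manifold as an $S^k$-family of loops $g_{a,s}$. Form the metrics $dt^2+g_{a,s(t)}$ on a cylinder, with $s(t)$ slowly increasing, and complete the cylinder to $M$ by pieces of positive scalar curvature that do not depend on $a$. The resulting $S^k$-family has the same index as the original one.
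\end{enumerate}

As $\Sigma\neq-\Sigma$ in $\Theta_{10}$, every diffeomorphism of $\Sigma$ preserves the orientation. This lets us pass to the moduli space.

\begin{lem}\label{lem:descent}
A loop in $\cR^{\inv}(\Sigma)$ with nonzero index has infinite order in $H_1(\cM^{\inv}(\Sigma);\bfZ)$.
\end{lem}

\begin{proof}
Let $\cR$ be the component containing the loop and $\Gamma\subset\Diff(\Sigma)$ its stabiliser. Every diffeomorphism of $\Sigma$ is isotopic to one supported in a disc, so $\pi_0(\Diff(\Sigma))$ is a quotient of $\pi_0(\Diff_\partial(D^{10}))\cong\Theta_{11}$. In particular $\pi_0(\Gamma)$ is finite. The lifts of elements of $\Gamma$ to the universal cover $\widetilde{\cR}$ form a covering group $\widetilde{\Gamma}$ of $\Gamma$, and there is an exact sequence
\[\pi_1(\Gamma)\longrightarrow\pi_1(\cR)\longrightarrow\pi_0(\widetilde{\Gamma})\longrightarrow\pi_0(\Gamma)\]
whose first map is induced by an orbit map.

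The total space of a $\Sigma$-bundle over $S^2$ has no cohomology in degrees $4$, $6$, and $8$. Its signature therefore vanishes, and hence so does its only possible Pontrjagin number $p_3$. Applying \ref{a} to twice a given loop of diffeomorphisms, we see that $\ind$ vanishes on the image of $\pi_1(\Gamma)$. It thus defines a conjugation-invariant homomorphism on a normal subgroup of finite index in $\pi_0(\widetilde{\Gamma})$. By transfer, this extends to a homomorphism $\chi\colon\pi_0(\widetilde{\Gamma})\to\bfQ$.

Give $\bfQ$ the discrete topology and let $\widetilde{\Gamma}$ act on it by translation through $\chi$. We claim that
\[(\widetilde{\cR}\times\bfQ)/\widetilde{\Gamma}\longrightarrow\cR/\Gamma\]
is a principal $\bfQ$-bundle. By Ebin's slice theorem \cite{Ebin}, the orbit of $g\in\cR$ has a neighbourhood $\Gamma\times_KS$, where $K$ is the isometry group of $g$ and $S$ is a contractible slice. Choose a lift $\widetilde{S}$ of $S$. The stabiliser in $\widetilde{\Gamma}$ of the lift of $g$ is a copy of $K$, and the preimage of the neighbourhood is $\widetilde{\Gamma}\times_K\widetilde{S}$. As $\pi_0(K)$ is finite, $\chi$ vanishes on $K$, so over $S/K$ our map is the projection $S/K\times\bfQ\to S/K$. This proves the claim. The monodromy of this bundle along the image of a loop in $\cR$ is, up to sign, the index of that loop, and $\cR/\Gamma$ is a component of $\cM^{\inv}(\Sigma)$.
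\end{proof}

We therefore need a loop of positively curved metrics on $\Sigma$ with nonzero index. We obtain it from a $3$-parameter family on $S^8$ by twice trading a parameter for a dimension. The next lemma does this, and is an analogue for sectional curvature of the necks used by Perelman \cite{Per} for Ricci curvature. We write $g_\st$ for the round metric.

\begin{lem}\label{lem:neck}
Let $n\ge2$ and $k\ge1$ be such that $4$ divides $n+k+2$. Let $\varphi$ be an orientation-preserving diffeomorphism of $S^n$ such that $g_\st$ and $\varphi^*g_\st$ are joined by a path in $\cR^{\sect>0}(S^n)$. For every class in $\pi_{k+1}(\cR^{\sect>0}(S^n);g_\st)$ there is a class in $\pi_k(\cR^{\sect>0}(D^{n+1}\cup_\varphi D^{n+1}))$ with the same index up to sign. If $\varphi=\mathrm{id}$, it can be based at $g_\st$.
\end{lem}

\begin{proof}
Regard the given class as an $S^k$-family of loops and follow each loop by a fixed path to $\varphi^*g_\st$. This gives a smooth family $g_{a,s}$, with $a\in S^k$ and $s\in[0,1]$, whose sectional curvatures have a lower bound $\kappa>0$. Fix a smooth nondecreasing function $\rho\colon\bfR\to[0,1]$ which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For large $\ell$ put
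\[s(t)=\rho\big(\ell^{-1}\log(t/\ell)\big).\]
Choose a function $f$ on an interval $[0,T]$ which has $f''<0$ in the interior, equals $\sin t$ and $\sin(T-t)$ near the two ends, and equals $\sqrt{t}$ on $J=[\ell,\ell e^\ell]$. Then
\[dt^2+f(t)^2g_{a,s(t)}\]
defines a family of metrics on $D^{n+1}\cup_\varphi D^{n+1}$. Away from $J$ these are rotationally symmetric with $f''<0$ and $|f'|<1$, so they are positively curved.

On $J$ we have $s'=O(\ell^{-1}t^{-1})$ and $s''=O(\ell^{-1}t^{-2})$. The level sets have shape operator $A=f'/f+s'B$, where $B=\tfrac12g_{a,s}^{-1}\partial_sg_{a,s}$ is bounded together with its derivatives. Let $v,w$ be orthonormal and tangent to a level set. The radial curvature operator is $-A'-A^2$, and together with the Gauss and Codazzi equations this gives
\[\sect(v,\partial_t)=\big(\tfrac14+O(\ell^{-1})\big)t^{-2},\qquad \sect(v,w)\ge\kappa t^{-1}-O(t^{-2}),\]
\[R(v,w,v,\partial_t)=O(s'/f)=O(\ell^{-1})t^{-3/2}.\]
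Every plane is spanned by vectors of the form $v$ and $\cos\theta\,\partial_t+\sin\theta\,w$. As $t\ge\ell$, its curvature is positive once $\ell$ is large.

To compute the index, choose a concave function $f_1$ which agrees with $f$ near the ends and equals $1$ on $J$, and replace $f$ by $(1-\tau)f+\tau f_1$ for $\tau\in[0,1]$. On $J$ this is concave, is at most $\sqrt t$, and has logarithmic derivative at most $1/(2t)$. The scalar curvature there is thus at least $n(n-1)\kappa t^{-1}-O(t^{-2})>0$, and it is positive elsewhere by concavity. At $\tau=1$ we are in the situation of \ref{c}.

Finally, if $\varphi=\mathrm{id}$ we take the fixed path to be constant. The metric at the basepoint is then $dt^2+f^2g_\st$. It is joined to the round metric through positively curved metrics by rescaling so that $T=\pi$ and interpolating linearly between $f$ and $\sin$.
\end{proof}

Applying Lemma \ref{lem:neck} first on $S^8$ and then on $S^9$, we are reduced to finding
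\begin{enumerate}[label=(\Alph*)]
\item\label{A} a diffeomorphism $\varphi$ of $S^9$ such that $D^{10}\cup_\varphi D^{10}\cong\Sigma$, and such that $g_\st$ and $\varphi^*g_\st$ are joined by a path in $\cR^{\sect>0}(S^9)$;
\item\label{B} a class in $\pi_3(\cR^{\sect>0}(S^8);g_\st)$ with nonzero index.
\end{enumerate}

Both come from the same construction. Let $G=S^3\subset\bfH$ and let $V$ be an orthogonal representation of $G$ of dimension $n\ge3$. Write $\cG(V)$ for the group of smooth maps $b\colon S(V)\to G$ with $b(gx)=gb(x)g^{-1}$. Each such map gives an equivariant diffeomorphism $\hat b(x)=b(x)x$ of $S(V)$. It hence gives a $G$-manifold
\[\Sigma_b=D_+\cup_{\hat b}D_-,\]
where $D_\pm$ are copies of $D(V)$ and $x\in\partial D_-$ is identified with $\hat b(x)\in\partial D_+$. If $b=\pm1$, polar coordinates on $D_+$ identify $\Sigma_b$ with $S^n$.

That $\Sigma_b$ admits positive curvature is due to the authors cited above \cite{HLY,DHZ,GG}, who glue two positively curved discs. We need the metrics in families, so we give a version of their argument which involves no gluing.

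\begin{lem}\label{lem:star}
Given a smooth family $(b_a)$ in $\cG(V)$ over a compact manifold, there are $G$-invariant metrics of positive sectional curvature on the $\Sigma_{b_a}$ which depend smoothly on $a$. For all $a$ with $b_a=\pm1$ they give the same metric $g_0$ on $S^n$, and $g_0$ is joined to $g_\st$ by a path in $\cR^{\sect>0}(S^n)$.
\end{lem}

\begin{proof}
We omit $a$ from the notation, as all bounds will be uniform in it. Form the principal $G$-bundle
\[P=(D_+\times G)\cup(D_-\times G)\longrightarrow S^n\]
by identifying $(x,q)\in\partial D_-\times G$ with $(x,b(x)^{-1}q)$. It carries a second free action $g\star(x,q)=(gx,gq)$, which commutes with the principal one. The map $(x,q)\mapsto q^{-1}x$ identifies the quotient by $\star$ with $\Sigma_b$, and the principal action induces the given action on $\Sigma_b$.

Use polar coordinates $(t,x)\in[0,T]\times S(V)$ on $S^n$, with $t=0$ the centre of $D_+$, and extend the trivialisation over $D_+$ to $t<T$. Let $\zeta$ be a fixed smooth function of $T-t$ which is $0$ for $T-t\ge\pi/4$ and $1$ for $T-t\le\pi/6$. Then
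\[\omega=q^{-1}dq+\zeta\cdot q^{-1}(b^{-1}db)q\]
is a $\star$-invariant connection on $P$; near $t=T$ it is the flat connection of the other trivialisation. We give $P$ the metric
\[dt^2+f(t)^2g_{S(V)}+r(t)^2|\omega|^2,\qquad r=\varepsilon e^{\varepsilon^2\psi(t)},\]
which is invariant under both actions. By O'Neill's formula it suffices to make the curvature positive on planes orthogonal to the $\star$-orbits.

The functions $f$ and $\psi$ depend on a large constant $C$, to be specified shortly. Choose $\Lambda$ with $|\xi x|\le\Lambda|\xi|$ for $\xi\in\mathrm{Im}\,\bfH$ and $x\in S(V)$, and choose $0<\eta<\tfrac12$ with $2\Lambda^2C\eta<\tfrac12$. Take $f$ with $f''<0$ on $(0,T)$ such that
\[f(t)=\eta\sin(t/\eta)\ \text{ on }[0,t_0],\qquad f(t)=\sin(T-t)\ \text{ on }[T-\tfrac\pi2,T],\]
where $t_0=\eta\arccos\eta>\eta$. This is possible for large $T$, and between these two intervals we have $0\le f'\le\eta$ and $f\le1$. Take $\psi$ such that
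\begin{itemize}
\item on $[0,\eta]$ its derivative increases from $0$ to $C$, with $\psi''\le2C/\eta$, and is linear near $0$;
\item on $[\eta,T]$ its derivative is nonincreasing, and equals $C\sin(T-t)$ for $T-t\le\pi/3$.
\end{itemize}

First consider the cap $T-t\le\pi/3$. Here the base has curvature $1$ and $\Hess\,\psi\le-C/2$. The curvature form $\Omega$ of $\omega$ and its covariant derivative have bounds independent of $C$, $\eta$, and $\varepsilon$. The submersion $P\to S^n$ has $A$-tensor $-\tfrac12\Omega$, and its fibres are umbilic round spheres of radius $r$. For $r\le1$, O'Neill's equations \cite[9.28]{Besse} therefore give the following description of the curvature operator on $\Lambda^2\mathcal{H}\oplus(\mathcal{H}\otimes\mathcal{V})\oplus\Lambda^2\mathcal{V}$, where $\mathcal{H}$ and $\mathcal{V}$ are the horizontal and vertical spaces. The three diagonal blocks are
\[1+O(r^2),\qquad -r^{-1}\Hess\,r\otimes1+Q+O(r^2),\qquad r^{-2}(1-|dr|^2),\]
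where $Q(v\otimes U,w\otimes U')$ is a constant multiple of $\langle\Omega(v,w),[r\omega(U),r\omega(U')]\rangle$. The off-diagonal blocks in positions $(1,2)$, $(1,3)$, and $(2,3)$ are $O(r+|dr|)$, $O(1)$, and $O(|dr|)$.

A decomposable bivector $(v+U)\wedge(w+U')$ has components $\alpha=v\wedge w$, $\beta=v\otimes U'-w\otimes U$, and $\gamma=U\wedge U'$. Since $Q$ is skew in $v,w$ and in $U,U'$, we have $Q(\beta,\beta)=O(|\alpha||\gamma|)$. The curvature form on this bivector is thus at least
\begin{multline*}
(1-cr^2)|\alpha|^2+(\nu-cr^2)|\beta|^2+r^{-2}(1-|dr|^2)|\gamma|^2\\
-c|\alpha||\gamma|-c(r+|dr|)|\alpha||\beta|-c|dr||\beta||\gamma|.
\end{multline*}
Here $\nu$ is the least eigenvalue of $-r^{-1}\Hess\,r$, and $c$ is independent of $C$, $\eta$, and $\varepsilon$. As $\varepsilon\to0$ we have $r/\varepsilon\to1$, $|dr|=O(\varepsilon^3)$, and $\nu\ge(C/2-o(1))\varepsilon^2$. In the variables $y_1=|\alpha|$, $y_2=\varepsilon|\beta|$, and $y_3=|\gamma|/\varepsilon$, the expression above is bounded below by a quadratic form which converges to
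\[y_1^2-cy_1y_2+(C/2-c)y_2^2+y_3^2.\]
We fix $C>2c+c^2/2$, so that this is positive definite. For small $\varepsilon$ all planes over the cap then have positive curvature.

Outside the cap, $\omega$ is trivial and the metric is a doubly warped product. Let $v,w$ be tangent to $S(V)$ and $U,U'$ be vertical. The curvature operator is diagonal, with eigenvalues
\[-\frac{f''}{f},\qquad\frac{1-f'^2}{f^2},\qquad-\frac{r''}{r},\qquad-\frac{f'r'}{fr},\qquad\frac{1-r'^2}{r^2}\]
on $\partial_t\wedge v$, $v\wedge w$, $\partial_t\wedge U$, $v\wedge U$, and $U\wedge U'$ respectively. The orthogonal complement of a $\star$-orbit is the graph of a linear map $L\colon\mathcal{H}\to\mathcal{V}$ with $L\partial_t=0$ and $\|L\|\le\mu=\Lambda f/r$. A plane in it is spanned by the lifts of $v$ and $\cos\theta\,\partial_t+\sin\theta\,w$ for some orthonormal $v,w$. The mixed component of the wedge of these lifts is
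\[\sin\theta\,(v\otimes Lw-w\otimes Lv)-\cos\theta\,\partial_t\otimes Lv.\]
So, with $(-)^+$ denoting the positive part, the curvature form on this wedge is at least
\[\cos^2\theta\Big(-\frac{f''}{f}-\mu^2\Big(\frac{r''}{r}\Big)^{+}\Big)+\sin^2\theta\Big(\frac{1-f'^2}{f^2}-2\mu^2\Big(\frac{f'r'}{fr}\Big)^{+}\Big).\]
As $\varepsilon\to0$ the two brackets converge uniformly to
\begin{equation}\label{eq:brackets}
-\frac{f''}{f}-\Lambda^2f^2(\psi'')^+\qquad\text{and}\qquad\frac{1-f'^2}{f^2}-2\Lambda^2f(f'\psi')^+.
\end{equation}
On $[0,t_0]$ both are at least $\eta^{-2}-2\Lambda^2C\eta>0$. On $[t_0,T]$ we have $\psi''\le0$, so the first is positive. The second is at least $\tfrac34-\tfrac12$ on $[t_0,T-\tfrac\pi2]$, and equals $1$ on $[T-\tfrac\pi2,T]$ because $f'\psi'\le0$ there. Hence a small $\varepsilon$ works everywhere.

If $b=\pm1$ then $\omega$ is trivial throughout, so the quotient metric $g_0$ does not depend on the sign. The last estimate then applies on all of $[0,T]$, and \eqref{eq:brackets} stays positive when $\psi$ is replaced by $\tau\psi$ for $\tau\in[0,1]$. We may therefore deform $\psi$ to $0$. Now $P$ is the product of $(S^n,dt^2+f^2g_{S(V)})$ with a round $3$-sphere of radius $\varepsilon$. Planes orthogonal to the $\star$-orbits project injectively to the first factor, so the quotient stays positively curved as we let $\varepsilon\to\infty$. It converges to $dt^2+f^2g_{S(V)}$, which is joined to $g_\st$ as in Lemma \ref{lem:neck}.
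\end{proof}

To obtain \ref{A} we use a theorem of Speran\c{c}a \cite[Theorem 1]{Spe}, see also \cite{GG}: the sphere $\Sigma$ is diffeomorphic to $\Sigma_b$ for some $b\in\cG(V)$, where $V=\bfR^3\oplus\bfH\oplus\mathrm{Im}\,\bfH$ with $G$ acting trivially, by left multiplication, and by conjugation. What matters is that $V=V_0\oplus\bfR$ has a trivial summand, so that $S(V)=S^9$ is the suspension of $S(V_0)$.

The two poles are fixed by $G$, so $b$ takes central values there. After an equivariant homotopy we may assume that $b$ is constant near each pole. Replacing $b$ by $-b$ if necessary, we may also assume that it equals $1$ near the first. Neither change affects the isotopy class of $\hat b$. Then $b$ is a path $(b_s)_{s\in[0,1]}$ in $\cG(V_0)$ from $1$ to $\pm1$, constant near its ends. Lemma \ref{lem:star} gives positively curved metrics $g_s$ on the $9$-spheres $\Sigma_{b_s}$, with $g_1=g_0$. In polar coordinates extending those of $D_+$, the formula
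\[\Phi_s(t,x)=\big(t,\hat b_{st/T}(x)\big)\]
defines a diffeomorphism $S^9\to\Sigma_{b_s}$, provided we replace $t/T$ by a smooth function which is $0$ near $t=0$ and $1$ near $t=T$. Indeed, $\Phi_s$ is then the identity near the centres of $D_+$ and $D_-$, in their respective coordinates. Thus $\Phi_s^*g_s$ is a path in $\cR^{\sect>0}(S^9)$ from $g_0$ to $\Phi_1^*g_0$. As $\Phi_1$ is isotopic to $\hat b$ and $g_0$ is joined to $g_\st$, we may take $\varphi=\Phi_1$.

It remains to establish \ref{B}. Take $V=\bfH^2$, so that $\cG(V)$ is the gauge group of the Hopf bundle $S^7\to\bfH P^1$. Let $u$ and $z$ be the generators of $H^4(S^4\times\bfH P^1)$ coming from the two factors, where $z$ is $-c_2$ of the Hopf bundle. As $\pi_7(\bfH P^\infty)$ is finite, for some $N\neq0$ there is a quaternionic line bundle $\xi$ over $Z_0=S^4\times\bfH P^1$ with
\[e=-c_2(\xi)=z+Nu.\]
Bundles of this kind also underlie the exotic $11$-spheres of \cite{DHZ}. We orient $\xi$ so that $e$ is its Euler class, and note that $p(\xi)=(1+e)^2$.

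The bundle $\xi$ is clutched along the equator of $S^4$ by a based family $(b_a)_{a\in S^3}$ in $\cG(V)$. The manifolds $\Sigma_{b_a}$ form a smooth $S^8$-bundle $E\to S^3$, classified by an element of
\[\pi_3(\BDiff(S^8))\cong\pi_2(\mathrm{O}(9))\oplus\pi_3(\BDiff_\partial(D^8)).\]
This group is torsion by \cite[Theorem 4.1]{RW}. After pulling $\xi$ back along a self-map of $S^4$ of nonzero degree, which multiplies $N$ by that degree, we may therefore choose a trivialisation $E\cong S^3\times S^8$ which is the identity over the basepoint. Lemma \ref{lem:star} then provides a family $(g_a)_{a\in S^3}$ in $\cR^{\sect>0}(S^8)$ based at $g_0$.

To find its index, let $Z$ be the disc bundle of $\xi$. Its boundary is $(D^4\times S(V))\cup_{\hat b}(D^4\times S(V))$. Attaching a copy of $D^4\times D(V)$ along each of these two pieces gives a $12$-manifold $W$ with
\[\partial W=(S^3\times D(V))\cup_{\hat b}(S^3\times D(V))=E.\]
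Scalar multiplication on $\xi$ and on $V$ extends the $G$-action from $E$ to $W$, and this action is free away from its fixed points. Informally, $W$ is a twisted $S^4\times\bfH P^2$ in which the top cells of the fibres over the equator have been left out. We close it up to
\[X=W\cup_E(D^4\times S^8).\]
The complement $Z'$ of the interior of $Z$ in $X$ is obtained from $D^4\times S^8$ by attaching two $4$-handles. Since $H^i(X,Z)\cong H_{12-i}(Z')$, it follows that $H^i(X;\bfZ/2)=0$ for $i=1,2$, so $X$ is spin. It also follows that $H^6(X;\bfQ)=0$, so $X$ has signature zero.

\begin{lem}\label{lem:filling}
The family $(g_a)$ has index $\pm\hat{A}(X)$.
\end{lem}

\begin{proof}
Choose a $G$-invariant horizontal distribution on $E$, and form the submersion metric with fibres $g_a$ and base the round $S^3$. Extend it to an invariant metric $h$ on $W$ which is a product near the boundary. Let $h_t$ be its Cheeger deformation, that is, the quotient of $(W,h)\times(G,t^{-1}g_\st)$ by the diagonal action. This is again a product near the boundary.

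We claim that $h_t$ has positive scalar curvature for large $t$, which is a form of the theorem of Lawson--Yau \cite{LY}. If not, there are $t_i\to\infty$ and points $p_i$ at which $\scal(h_{t_i})\le0$. Let $\delta_i$ be the distance from $p_i$ to the fixed set. After passing to a subsequence there are two cases.
\begin{itemize}
\item Suppose $t_i\delta_i^2\to\infty$. The horizontal lifts of the three orbit directions then become tangent to $G$, so in O'Neill's formula they contribute $(6-o(1))t_i$ to the scalar curvature. All other contributions are bounded below.
\item Suppose $t_i\delta_i^2$ is bounded. Then $t_ih_{t_i}$ converges smoothly near $p_i$ to the Cheeger deformation of a flat $\bfR^{12-4j}\times\bfH^j$ with $j\in\{1,2\}$. This has nonnegative sectional curvature. Its scalar curvature is positive, by the curvature of $G$ away from the fixed set and by the $A$-tensor along it.
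\end{itemize}
Both cases give a contradiction, which proves the claim.

The restriction of $h_t$ to $E$ is the submersion metric with the same base and horizontal distribution whose fibres are the Cheeger deformations $g_{a,t}$ of the $g_a$. These are positively curved for all $t\ge0$, so the families $(g_{a,t})$ and $(g_a)$ have the same index. If the base metric is multiplied by $\lambda$, then by \cite[9.37]{Besse} the scalar curvature of $E$ at each point is a concave quadratic function of $1/\lambda$. For large $t$ it is positive at $1/\lambda=1$ and at $1/\lambda=0$, hence for all $\lambda\ge1$. For $\lambda\gg0$ we may also move the horizontal distribution to the one given by the trivialisation, keeping $\scal>0$. Inserting this isotopy in a long collar of $W$, we can apply \ref{b}.
\end{proof}

Finally we evaluate $\hat{A}(X)$. As $Z_0$ is stably parallelisable, $p(TX)$ restricts on $Z_0$ to $(1+e)^2$. The Poincar\'e dual of $Z_0$ restricts to $e$, so $p_1(TX)-2\,\mathrm{PD}[Z_0]$ vanishes on $Z$. It is therefore dual to a class in $H_8(Z')$, and this group is generated by the sphere $0\times S^8$. That sphere has trivial normal bundle, so $p_1^2$ and $p_2$ vanish on it. Orienting $X$ so that $\int_{Z_0}e^2=2N$, we find
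\[\textstyle\int_Xp_1^3=2\int_{Z_0}(2e)^2=16N\qquad\text{and}\qquad\int_Xp_1p_2=2\int_{Z_0}e^2=4N.\]
As in \cite{KKRW}, the remaining Pontrjagin number is forced by the signature theorem:
\[\textstyle0=\int_X(62\,p_3-13\,p_1p_2+2\,p_1^3),\qquad\text{so}\qquad\int_Xp_3=\tfrac{10}{31}N.\]
We conclude that
\[\hat{A}(X)=\int_X\frac{-16\,p_3+44\,p_1p_2-31\,p_1^3}{967680}=-\frac{N}{2976}\neq0.\]
This establishes \ref{B}, and with it the Theorem and the Corollary.

\begin{rem}\label{rem:standard}
Taking $\varphi=\mathrm{id}$ in the second application of Lemma \ref{lem:neck} gives a loop of positively curved metrics on the standard $S^{10}$ with nonzero index. The proof of Lemma \ref{lem:descent} shows that it has infinite order in the first homology of the quotient by the orientation-preserving diffeomorphisms. However, a reflection preserves the component of the round metric and changes the sign of the index, so the index does not descend to $\cM^{\sect>0}(S^{10})$. The exotic smooth structure is used only to rule out orientation-reversing diffeomorphisms.
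\end{rem}

\begin{rem}\label{rem:higher}
Lemma \ref{lem:descent} rests on the vanishing of $H^1(\mathrm{B}K;\bfQ)$ for every compact Lie group $K$, and so needs no information about which groups act on $\Sigma$. In higher degrees, metrics with circle symmetry contribute to the cohomology of the quotient, and the same argument is not available. We do not know whether $\pi_k(\cM^{\sect>0}(M))$ can be nontrivial for $k\ge2$.
\end{rem}

\end{document}
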